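\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{lemme}{Lemma}[section]
\newtheorem{prop}[lemme]{Proposition}
\newtheorem{cor}[lemme]{Corollary}
\newtheorem{definition}[lemme]{Definition}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{propC}{Proposition C}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\e{\varepsilon}
\def\L{\mathcal L}
\def\dd{\mathfrak d}
\def\id{\mathrm{id}}

\title{\textbf{Arnold diffusion in a full neighborhood\\ of a convex integrable system}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h$ be a convex integrable Hamiltonian with $d\geq2$ actions. For a time-periodic Hamiltonian $H$ close to $h$, let $\dd(H)$ be its distance to the integrable systems, up to symplectic changes of variables. We prove that for every $b>0$ there is a $C^r$ ball centered at $h$ in which an open and dense set of Hamiltonians have an orbit whose frequency drifts by more than $\dd(H)^b$. The same holds in the $C^\infty$ topology. In contrast with the known genericity theorems on Arnold diffusion, no cusp is removed from the ball, and the size of the perturbation is not restricted in terms of its shape. In exchange, the length of the drift is an arbitrarily small power of $\dd(H)$ rather than a constant.

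As an application, we show that robust stability forces integrability to any prescribed order, and we treat autonomous systems with at least three degrees of freedom.
\end{abstract}

\section{Introduction}

The example of Arnold \cite{Arn64} rests on a chain of whiskered tori linked by heteroclinic orbits. The passage from such a chain to a drifting orbit is well understood. It follows for instance from the inclination lemma of Sabbagh \cite{Sab}, which applies to arbitrary minimal sets inside a normally hyperbolic manifold. The harder question, raised in \cite{Arn64,Arn94}, is whether a typical nearly integrable system has drifting orbits at all.

For convex systems, a positive answer was announced by Mather \cite{Mat04}. Proofs were given by Kaloshin and Zhang \cite{KZ} and by Cheng \cite{Che} for two and a half degrees of freedom, by Marco \cite{Mar} for three, and by Bernard, Kaloshin and Zhang \cite{BKZ} and Cheng and Xue \cite{CX} in higher dimensions. A recent preprint of Gulkanov \cite{Gul} treats generic analytic systems without convexity. All these results have the same logical form. One first chooses a generic perturbation $f$, and then considers $h+\e f$ for $\e$ smaller than a threshold which depends on $f$. The systems obtained in this way fill what Mather called a cusp. A cusp is not known to be dense in any neighborhood of $h$: the theorems are silent when the averaged potentials are degenerate, or are small compared with the rest of the perturbation. Outside the cusp, generic transitivity is known for symplectic maps in the $C^1$ topology \cite{ABC}. In the smooth category, the construction of Douady \cite{Dou} makes a KAM torus unstable, but only on a scale which shrinks with the size of the modification.

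The present paper gives a diffusion theorem which holds on an open and dense subset of a whole ball centered at $h$. We denote by $\dd(H)$ the $C^0$ distance from $H$ to the integrable Hamiltonians, computed after the best change of variables. Given $b>0$, we prove that a generic $H$ in a fixed ball has an orbit along which the frequency, measured on arbitrarily long time intervals, varies by more than $\dd(H)^b$. For comparison, when the perturbation has size $\e$, a resonance has width $O(\e^{1/2})$, and the confinement radius in Nekhoroshev's theory \cite{Nek} is a fixed power of $\e$ depending on the dimension. Our exponent $b$ is as small as one likes.

The proof has two parts. We first establish generic diffusion along a simple resonance, assuming only that the averaged potential is not too close to a constant. Its maximum may be degenerate, or be reached on a complicated set. There is then no normally hyperbolic cylinder, and the inclination lemma is replaced by elementary estimates on the action. The drifting orbit is a constrained minimizer, as in the works of Mather \cite{Mat93}, Bessi \cite{Bes}, Cheng and Yan \cite{CY} and Bernard \cite{Ber}. The transversality is supplied by a random perturbation, through an argument modelled on the isolation lemma of \cite{MVV}. In the second part, we run a Newton scheme with smoothing \cite{Mos} on a full open set of actions. As long as all resonant terms are negligible, the scheme brings $H$ closer to an integrable system. When it stops, it exhibits a resonance to which the first part applies. The idea of exploiting the obstruction at which a KAM scheme stops appears, in another context, in \cite{DK}.

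Let us be explicit about what is not achieved. The strongest form of Arnold's conjecture asks for a drift of order one on a dense subset of a full neighborhood, and we do not prove this. Our orbits follow a single piece of resonance and do not cross strong double resonances. We work with smooth convex systems, and we do not estimate the diffusion time.

\section{A reminder on minimizing measures and convention}

\subsection{General definitions}

We set $\T=\R/\Z$, fix $d\geq2$, and write
$$\A_R=\{(\theta,t,I)\in\T^d\times\T\times\R^d\,;\ |I|\leq R\}.$$
We fix a smooth function $h$ on $\R^d$ whose derivatives of order at least two are bounded, and a constant $K\geq1$ such that
\begin{equation}\label{conv}
K^{-1}\leq D^2h\leq K,\qquad |\nabla h(0)|\leq K .
\end{equation}
Any smooth function with positive definite Hessian near a closed ball has such an extension. Our Hamiltonians are defined on $\A_3$. The particular radii play no role.

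\begin{definition}
The \emph{mean velocity} of a solution on $[t,t']$ is $(\theta(t')-\theta(t))/(t'-t)$, where $\theta$ is lifted to $\R^d$. We say that $H$ has a \emph{$(T,\delta)$-drift} if it has a solution, defined on a compact interval and contained in the interior of $\A_3$, whose mean velocities on two subintervals of length at least $T$ differ by more than $\delta$.
\end{definition}

This is an open condition in the $C^2$ topology.

Let $E$ be the variable conjugate to $t$. A smooth function $\chi(\theta,t,I)$ with bounded derivatives is a Hamiltonian on $T^*\T^{d+1}$, whose time-one map we denote by $\Psi_\chi$. A \emph{change of variables} is a finite composition $\Phi$ of such maps. It preserves $t$, and $\Phi-\id$ does not depend on $E$. We set
$$\Phi^*H=(E+H)\circ\Phi-E .$$
The map $\Phi$ sends the solutions of $\Phi^*H$ to solutions of $H$, and it changes mean velocities on intervals of length $T$ by $O(1/T)$.

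\begin{definition}
Let $\delta_0=1/(2K)$. The \emph{distance to integrability} of $H$ is
$$\dd(H)=\inf\|\Phi^*H-h'\|_{C^0(\A_1)},$$
where $\Phi$ is a change of variables, $h'$ is a smooth function of $I$, and
$\|\Phi-\id\|_{C^2}+\|h'-h\|_{C^2}\leq\delta_0$.
\end{definition}

The function $\dd$ is $1$-Lipschitz for the $C^0$ norm.

\subsection{Minimizing measures}

Let $L(z,v)$, with $z=(\theta,t)\in\T^{d+1}$ and $v\in\R^d$, be a smooth Tonelli Lagrangian. A closed one-form $\eta$ on $\T^{d+1}$ is identified with the function $\eta(z)(v,1)$. A probability measure on $\T^{d+1}\times\R^d$ is \emph{closed} if it has finite first moment and exact forms have zero integral. We set
$$\alpha=-\inf\Big\{\int(L-\eta)\,d\mu\,;\ \mu\text{ closed}\Big\}.$$
The measures which achieve the infimum are called \emph{minimizing}. They depend only on the cohomology class of the restriction of $\eta$ to $\{t=0\}$. The following facts are classical \cite{Mat91,Mat93,Man,Ber}.

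\begin{propA}
Minimizing measures exist and have compact support. Closed curves have nonnegative action for $L-\eta+\alpha$. Through each point of the projection to $\T^{d+1}$ of the support of a minimizing measure, there are closed curves of arbitrarily long duration and arbitrarily small action.
\end{propA}

\begin{propB}[Ma\~n\'e \cite{Man}]
Given countably many closed forms, there is a residual set of $V\in C^\infty(\T^{d+1})$ such that $L-V$ has a unique minimizing measure for each of them.
\end{propB}

We will also use the Hamiltonian Kupka--Smale theorem.

\begin{propC}[Robinson \cite{Rob}]
For $s$ large or $s=\infty$, there is a dense set of $H\in C^s(\A_3)$ whose periodic orbits in the interior of $\A_3$ are all nondegenerate, and hence isolated among those of the same period.
\end{propC}

\noindent\textbf{Convention.} The letters $C$ and $c_*$ denote large and small positive constants which do not depend on $\e$. A constant which may depend on $\e$ and on the system is denoted by $C_\e$. The parameter $\e$ is always assumed small enough.

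\section{A diffusion theorem without cusp}

We give two statements. The first one concerns a Hamiltonian in resonant normal form. The second one is the main result, and holds in a full neighborhood of $h$.

\subsection{Theorem 1: along a resonance}

Let $\nu=(k,l)\in\Z^d\times\Z$ be primitive, with $k\neq0$, and let $\phi=k\cdot\theta+lt-\phi_0$, where $\phi_0$ is a constant. We consider a smooth Hamiltonian
$$H=h(I)+Z(\phi,I)+R(\theta,t,I)$$
on $\T^{d+1}\times\R^d$, where $h$ satisfies (\ref{conv}), $Z$ is $1$-periodic in $\phi$, and $Z$, $R$ have compact support in $I$. Let $\Gamma$ be a compact smooth arc contained in $\{|I|\leq3\,;\ k\cdot\nabla h(I)+l=0\}$. We set $w=\e^{1/100}$ and we suppose that
\begin{itemize}
\item[(H1)] $|\nu|\leq\e^{-1/100}$,
\item[(H2)] $\|Z\|_{C^3}\leq\e^{9/10}$ and $\|R\|_{C^3}\leq\e^{15}$,
\item[(H3)] $Z(\phi,c)\leq\max Z(\cdot,c)-\e^{5/3}$ for all $c\in\Gamma$ and $|\phi|\leq w$.
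\end{itemize}

\begin{thmone}
There exists $\e_1=\e_1(d,K)>0$ with the following property. If $\e\leq\e_1$ and {\rm(H1)--(H3)} hold, then there are smooth functions $F$, arbitrarily $C^\infty$-small on compact sets, such that for every $T$ the Hamiltonian $H+F$ has a solution on a compact interval along which
\begin{itemize}
\item[-] the action $I$ stays within distance $\e^{1/7}$ of $\Gamma$,
\item[-] $I$ is within distance $\e^{1/7}$ of one endpoint of $\Gamma$ during an initial interval of length at least $T$, and of the other endpoint during a final interval of length at least $T$.
\end{itemize}
\end{thmone}

Nothing is assumed about the maxima of $Z$. Note also that $F$ may be arbitrarily small compared with $R$, so that $R$ cannot be treated as an error term in the transversality argument.

\subsection{Theorem 2: in a full neighborhood}

\begin{thmtwo}
For every $b>0$ there exist an integer $r$ and $\eta_0>0$ with the following property. Let $s\geq r$ be an integer or $\infty$, and equip
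$$\mathcal U=\{h+f\,;\ f\in C^s(\A_3),\ \|f\|_{C^r}<\eta_0\}$$
with the $C^s$ topology. Then for every $T>0$, the set
$$\mathcal O_T=\{H\in\mathcal U\,;\ \dd(H)>0\text{ and $H$ has a $(T,\dd(H)^b)$-drift}\}$$
is open and dense in $\mathcal U$.
\end{thmtwo}

\noindent\emph{\textbf{Comments.}} The radius $\eta_0$ depends only on $h$ and $b$. The residual set $\bigcap_T\mathcal O_T$ consists of systems for which the drift is observed on arbitrarily long time intervals. The proof gives more than the statement. Given $H$, it produces a number $\e\geq\dd(H)$ and coordinates in which $H$ is $\e$-close to an integrable system. In these coordinates, arbitrarily small perturbations of $H$ have orbits whose action varies by a quantity at least of order $\e^{b/2}$. In particular, the length of the drift does not tend to zero with the additional perturbation.

\section{Proof of Theorem 1}

\subsection{The normalized Lagrangian}

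Set $G=h+Z$. For $c\in\Gamma$, let $\sigma_c(\phi)$ be the point where the strictly convex function $\sigma\mapsto G(\phi,c+\sigma k)+\sigma l$ reaches its minimum, and let $U_c(\phi)$ be this minimum. We set
$$v_c(\phi)=\partial_IG(\phi,c+\sigma_c(\phi)k),\qquad D_c=\max U_c-U_c .$$
Then $k\cdot v_c+l=0$. Since $c$ is resonant, (H2) gives $|\sigma_ck|\leq C\e^{9/10}$ and $U_c=h(c)+Z(\cdot,c)+O(\e^{9/5})$. Therefore
\begin{equation}\label{D}
0\leq D_c\leq C\e^{9/10},\qquad |D_c''|+|v_c'|\leq1,\qquad D_c(\phi)\geq\e^{17/10}\ \text{ for }|\phi|\leq w .
\end{equation}
Consider the closed form $\eta_c=c\cdot d\theta+\sigma_c(\phi)\,d\phi$. Let $\Gamma'$ be a countable dense subset of $\Gamma$ which contains its endpoints. By Proposition B, we can choose $V(\theta,t)$, arbitrarily $C^\infty$-small and with $\|V\|_{C^3}\leq\e^{15}$, such that the Lagrangian $L$ of $H+V$ has a unique minimizing measure for each $\eta_c$, $c\in\Gamma'$. Let $\alpha_c$ be the corresponding constant, and set
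$$\L_c=L-\eta_c+\alpha_c .$$

Let $L_0$ be the Lagrangian of $G$, so that $|L-L_0|\leq2\e^{15}$. The Fenchel inequality at the momentum $c+\sigma_ck$ shows that $L_0-\eta_c+U_c$ lies between $c_*|v-v_c|^2$ and $C|v-v_c|^2$. Moreover, the linear motion with velocity $v_c$ on a level of $\phi$ where $U_c$ is maximal carries a closed measure. Hence $|\alpha_c-\max U_c|\leq2\e^{15}$, and
\begin{equation}\label{L}
c_*|v-v_c(\phi)|^2+D_c(\phi)-4\e^{15}\leq\L_c\leq C|v-v_c(\phi)|^2+D_c(\phi)+4\e^{15}.
\end{equation}
We also have $|\partial_\theta L|\leq1$, $|\partial_vL|\leq C(1+|v|)$ and
\begin{equation}\label{cc}
|\L_c-\L_{c'}|\leq C_\e|c-c'|(1+|v|).
\end{equation}

We work on the cover $\widehat M=\R^{d+1}/(\Z^{d+1}\cap\nu^\perp)$ of $\T^{d+1}$, on which $\phi$ is real valued. Let $\tau$ be the deck transformation which adds $1$ to $\phi$. A \emph{path} is an absolutely continuous curve $t\mapsto(\theta(t),t)$. We set
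$$X=\{z\in\widehat M\,;\ t\in\Z,\ |\phi|\leq w/2\},$$
which we identify with a subset of $\T^d$.

A \emph{kick} is a smooth function $W\geq0$ on $\T^d$, supported in $X$, with $\|W\|_{C^1}\leq\e^{15}$. Given a kick, the \emph{action} of a path $\gamma$ defined on $[t_0,t_1]$ is
$$A_c(\gamma)=\int_{t_0}^{t_1}\L_c\,dt+\sum_{n\in\Z\cap[t_0,t_1)}W(\theta(n)).$$
It is additive under concatenation. All the estimates below are uniform with respect to $W$. The quantities $\L_c$ and $\alpha_c$ do not depend on $W$.

\subsection{Wells and walls}

Divide $\T$ into $\lceil\e^{-3}\rceil$ equal closed intervals. Such an interval, or any of its lifts to $\R$, is called a \emph{well} for $c$ if $D_c\leq\e^{12}$ at one of its points. We say that a point $z$ is in a well if $\phi(z)$ is. By (\ref{D}), $D_c\leq C\e^6$ on a well. Hence the wells do not meet the \emph{wall} $[-w,w]+\Z$. Outside the wells, $\L_c\geq\e^{12}/2$.

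\begin{lemme}\label{close}
If $z,z'\in\widehat M$ are in the same well, there is a path from $z$ to $z'$ with action at most $\e^{11/2}$.
\end{lemme}

\begin{proof}
Choose $\phi_*$ in the well with $D_c(\phi_*)\leq\e^{12}$, and set $v_*=v_c(\phi_*)$. With the constant velocity $v_*+(\phi_*-\phi(z))k/|k|^2$, one goes from $z$ to a point $z_1$ of the level $\phi_*$ in unit time. The cost is at most $C\e^6$. In the same way, one goes from a point $z_2$ of this level to $z'$.

The lattice $\Z^{d+1}\cap\nu^\perp$ contains $d$ independent vectors of length at most $|\nu|$. So we can choose lifts to $\R^{d+1}$ such that $z_2-z_1=\e^{-6}(v_*,1)+O(|\nu|)$. The straight segment between them stays on the level $\phi_*$, and its action is at most $C|\nu|^2\e^6$. The whole path stays in the well, so it receives no kick.
\end{proof}

We set $\kappa=\e^{7/4}$, and we say that a path is \emph{cheap} if its action is at most $\e^{1/3}$.

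\begin{lemme}\label{lower}
\begin{enumerate}
\item Every path has action at least $-\e^2$.
\item A path of duration at least $1$ on which $\phi$ meets $[-3w/4,3w/4]+\Z$ has action at least $\kappa$.
\item Every subarc of a cheap path has action at most $2\e^{1/3}$. If its duration is at most $1$, then $\int|v-v_c|^2\leq C\e^{1/3}$ on it, and $\phi$ varies by at most $w/100$.
\end{enumerate}
\end{lemme}

\begin{proof}
Suppose first that the two ends of a path are in the same well modulo $1$. By Lemma~\ref{close}, its projection can be completed into a closed curve of $\T^{d+1}$. By Proposition~A and since $W\geq0$, its action is at least $-\e^{11/2}$.

For a general path, consider the first well that it meets, modulo $1$, and remove the arc between its first and last visits to this well. Repeat with the rest of the path. Each well is used at most once, so we remove at most $2\e^{-3}$ arcs. On what remains, $\L_c>0$. This proves item 1.

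For item 2, take a subarc of duration $1/2$ which starts or ends at a point where $\phi\in[-3w/4,3w/4]+\Z$. If it stays in the wall, its action is at least $\e^{17/10}/3$. Otherwise, it contains an arc inside the wall on which $\phi$ varies by $w/4$. Since $\dot\phi=k\cdot(v-v_c)$, this arc has action at least $c_*w^2/|k|^2$, which is larger. By item 1, the two remaining parts of the path contribute at least $-2\e^2$.

Item 3 follows from item 1, from (\ref{L}), and from $|k|\e^{1/6}=o(w)$.
\end{proof}

\subsection{The incoming and outgoing actions}

Let $c\in\Gamma'$. Since $\L_c$ has zero integral for the minimizing measure, the projected support of this measure meets a well. We fix a point of this intersection, and we denote by $z_c\in\widehat M$ its lift with $w<\phi(z_c)<1-w$. For $x\in X$, we set
$$u_c^-(x)=\inf\{A_c(\gamma)\,;\ \gamma\text{ from }\tau^{-1}z_c\text{ to }x\},\qquad
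u_c^+(x)=\inf\{A_c(\gamma)\,;\ \gamma\text{ from }x\text{ to }z_c\},$$
the duration being free.

One can go from $x$ to the level of $z_c$ in time $\e^{-9/20}$, with a velocity of the form $v_c(\phi)+\mathrm{const}\cdot k$, at a cost $O(\e^{9/20})$. By Lemma~\ref{close}, and symmetrically for $u_c^-$,
\begin{equation}\label{up}
-\e^2\leq u_c^\pm\leq\e^{2/5}.
\end{equation}
Nearly optimal paths are therefore cheap, and have duration at least $1$. By modifying them on their first or last unit of time, we see that $u_c^\pm$ are locally $C$-Lipschitz.

\begin{lemme}\label{return}
Let $\gamma$ be a cheap path from $x\in X$ to $z_c$. If $\gamma$ is on the level $\phi(x)$ at least one unit of time after its start, then $A_c(\gamma)\geq u_c^+(x)+\kappa/2$.

Similarly, if a cheap path from $\tau^{-1}z_c$ to $x$ is on the level $\phi(x)$ at least one unit of time before its end, its action is at least $u_c^-(x)+\kappa/2$.
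\end{lemme}

\begin{proof}
Let $t_1$ be the time in the statement, and let $t_2$ be the first later time at which $\gamma$ is in a well. Since $\L_c\geq\e^{12}/2$ in between, $t_2-t_1\leq\e^{-12}$.

Translate the arc $\gamma|_{[t_1,t_2]}$ in $\widehat M$ so that it starts at $x$. This translation preserves $\phi$, hence $L_0-\eta_c$. It therefore changes the action by at most $C\e^{15}\e^{-12}=C\e^3$. The translated arc ends in the same well as $\gamma(t_2)$. We join it to $\gamma(t_2)$ by Lemma~\ref{close}, and then follow $\gamma$.

This shows that the part of $\gamma$ after $t_1$ has action at least $u_c^+(x)-C\e^3$. By Lemma~\ref{lower}, the part before $t_1$ has action at least $\kappa$. The second assertion is obtained by reversing the roles of the two ends.
\end{proof}

The next lemma says that the kick acts locally on $u_c^\pm$.

\begin{lemme}\label{local}
Let $B\subset X$ be a ball of radius $\e^2$. The restrictions to $B$ of $u_c^-$ and of $u_c^+-W$ do not change when the kick $W$ is modified inside $B$.
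\end{lemme}

\begin{proof}
Let $x\in B$, and let $\gamma$ be a path from $x$ to $z_c$ with action at most $u_c^+(x)+\kappa/10$. It is enough to prove that $\gamma$ meets no $\tau^jB$ at a later integer time. Indeed, this applies to both kicks, and gives an inequality in each direction. Suppose that $\gamma$ passes through $\tau^jx'$ with $x'\in B$.

If $j=0$, Lemma~\ref{lower} gives $A_c(\gamma)\geq\kappa+u_c^+(x')\geq\kappa+u_c^+(x)-C\e^2$.

If $j<0$, the path must later cross the level $\phi(x)$, and Lemma~\ref{return} applies.

If $j>0$, the path has crossed the level of $z_c$ before reaching $\tau^jx'$. The part of $\gamma$ after this crossing has action at least $\kappa$ by Lemma~\ref{lower}. By Lemma~\ref{close}, it can be replaced with a path of action at most $\e^{11/2}$.

Each case contradicts the choice of $\gamma$. The proof for $u_c^-$ is the same, except that the kick at the final point is not counted.
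\end{proof}

\subsection{Long paths between two consecutive walls}

\begin{lemme}\label{long}
Let $c\in\Gamma'$ and $\zeta>0$.
\begin{enumerate}
\item For all $x,y\in X$, there are arbitrarily long paths from $x$ to $\tau y$ with action at most $u_c^+(x)+u_c^-(y)+\zeta$.
\item There exists $T_0$ such that, for all $x,y\in X$, every path from $x$ to $\tau y$ of duration at least $T_0$ has action at least $u_c^+(x)+u_c^-(y)-\zeta$.
\end{enumerate}
\end{lemme}

\begin{proof}
Proposition A gives long closed curves through the projection of $z_c$, with arbitrarily small action for $W=0$. By Lemma~\ref{lower}, they avoid $\{\phi\in[-3w/4,3w/4]+\Z\}$. So they receive no kick and lift to closed curves through $z_c$. Inserting one of them between nearly optimal paths from $x$ to $z_c$ and from $z_c$ to $\tau y$ proves item 1.

Suppose that item 2 fails along a sequence of paths whose durations tend to infinity. By (\ref{up}), these paths are cheap. By (\ref{L}) and since $W\geq0$, their empirical measures accumulate on closed measures with $\int\L_c\leq0$. They therefore converge to the unique minimizing measure. Consequently, the paths pass at distance $o(1)$ from some $\tau^jz_c$, at a time which is more than two units away from both ends. At a cost $o(1)$, we may suppose that they pass through $\tau^jz_c$.

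If $j=0$, the action is at least $u_c^+(x)+u_c^-(y)$, which is a contradiction.

If $j<0$, the path later crosses the level $\phi(x)$, and then the level of $z_c$. At this last crossing, we insert a detour through $z_c$, which costs at most $2\e^{11/2}$ by Lemma~\ref{close}. Lemma~\ref{return} applies to the part of the new path which precedes $z_c$. The total action is thus at least $u_c^+(x)+\kappa/2+u_c^-(y)$, again a contradiction.

The case $j>0$ is symmetric.
\end{proof}

\subsection{Pinning by a random kick}

Let $\delta>0$ be small, and let $c,c'\in\Gamma'$ satisfy $|c-c'|\leq\delta$. We set
$$B_{c,c'}=u_c^-+u_{c'}^+,\qquad \beta_{c,c'}=\min_XB_{c,c'} .$$
We have no modulus of continuity for $c\mapsto u_c^\pm$, and this is why we work directly with these mixed functions.

\begin{lemme}\label{slide}
There is $x_0\in X$ with $|\phi(x_0)|\leq w/10$ and $B_{c,c'}(x_0)\leq\beta_{c,c'}+C_\e\delta$.
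\end{lemme}

\begin{proof}
Let $x$ be a minimum point, and suppose that $\phi(x)<-w/10$. Take a path from $x$ to $z_{c'}$ whose action $A_{c'}$ is at most $u_{c'}^+(x)+\delta$. Let $\gamma$ be its initial arc, up to the first integer time at which $\phi\geq-w/10$, and let $x_0$ be the end of $\gamma$.

By Lemma~\ref{return} and item 3 of Lemma~\ref{lower}, $\gamma$ stays in the wall and $|\phi(x_0)|\leq w/10$. Since $\L_{c'}\geq\e^{17/10}/2$ in the wall, the duration of $\gamma$ is at most $C_\e$. So (\ref{cc}) gives $|A_c(\gamma)-A_{c'}(\gamma)|\leq C_\e\delta$. We conclude by adding the inequalities
$$u_c^-(x_0)\leq u_c^-(x)+A_c(\gamma),\qquad u_{c'}^+(x_0)\leq u_{c'}^+(x)+\delta-A_{c'}(\gamma).$$
If $\phi(x)>w/10$, we use in the same way the final arc of a nearly optimal path for $u_c^-(x)$.
\end{proof}

For each $\delta$, choose $c_0,\dots,c_n\in\Gamma'$ such that $c_0$ and $c_n$ are the endpoints of $\Gamma$, $|c_i-c_{i-1}|\leq\delta$ and $n\leq C_\e/\delta$. We write $B_i=B_{c_{i-1},c_i}$ and $\beta_i=\beta_{c_{i-1},c_i}$.

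\begin{prop}\label{pin}
In any $C^\infty$ neighborhood of $0$, and for all small enough $\delta$, there is a kick $W$ with the following property. For $i=1,\dots,n$, there is a closed ball $Q_i$ in the interior of $X$ such that
$$\min_{\partial Q_i}B_i\geq\min_{Q_i}B_i+\delta^{2/3}/2 .$$
\end{prop}

\begin{proof}
Cover $X\cap\{|\phi|\leq w/4\}$ by finitely many closed balls $P_p$ of radius $\e^2/100$ which meet this set. Choose smooth functions $0\leq W_p\leq1$, equal to $1$ on $P_p$ and supported in the doubled ball $2P_p$. We set
$$W=\sum_p\xi_pW_p,$$
where the $\xi_p$ are independent and uniform in $[0,\varsigma]$. We fix $\varsigma>0$ so small that $W$ is always a kick in the given neighborhood. None of these choices depends on $\delta$.

Call a triple of indices \emph{admissible} if the three doubled balls are disjoint and lie in a ball $B\subset X$ of radius $\e^2$. Fix such a triple, fix $i$, and condition on the other variables $\xi_p$. By Lemma~\ref{local}, for each $p$ in the triple,
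$$\min_{P_p}B_i=\xi_p+m_p,$$
where $m_p$ does not depend on the three variables. If the set
$$\mathcal E_i=\{x\in X\,;\ B_i(x)\leq\beta_i+\delta^{2/3}\}$$
meets the three balls, then these three minima differ from each other by at most $\delta^{2/3}$. This has probability at most $(2\delta^{2/3}/\varsigma)^2$.

Summing over $i$ and over the triples, we get a total probability $O(\delta^{1/3})$. For small $\delta$, there is thus a kick for which no $\mathcal E_i$ meets the three balls of an admissible triple.

Let $x_0$ be given by Lemma~\ref{slide} for $B_i$. If $\mathcal E_i$ met the three spheres of center $x_0$ and radii $\e^2/4$, $\e^2/2$, $3\e^2/4$, it would meet the three balls of an admissible triple. So one of these spheres avoids $\mathcal E_i$. We take for $Q_i$ the ball which it bounds, and we use $C_\e\delta\leq\delta^{2/3}/2$.
\end{proof}

\subsection{Shadowing and end of the proof}

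Fix $\delta$ and $W$ as in Proposition~\ref{pin}. Let $g_i$ be a primitive on $Q_i$ of the restriction of $\eta_{c_{i-1}}-\eta_{c_i}$. Its oscillation is at most $C_\e\delta$. So, for $\delta$ small, the values of $B_i+g_i$ on $\partial Q_i$ exceed its minimum on $Q_i$ by at least $\delta^{2/3}/4$. Let $x_i^*$ be a minimum point. Fix also two points $x_0^*,x_{n+1}^*\in X$, and a number $\zeta>0$ with $2(n+1)\zeta<\delta^{2/3}/4$.

By Lemma~\ref{long}, we can choose integers $T_i\geq T$, for $0\leq i\leq n$, such that item 2 applies to $c_i$ with the duration $T_i$, and item 1 is achieved with this duration for the pair $(x_i^*,x_{i+1}^*)$.

Consider the concatenations of paths $\gamma_0,\dots,\gamma_n$, where $\gamma_i$ goes from $\tau^ix_i$ to $\tau^{i+1}x_{i+1}$ in time $T_i$, with $x_0=x_0^*$, $x_{n+1}=x_{n+1}^*$ and $x_i\in Q_i$ for $1\leq i\leq n$. By Tonelli's theorem, the functional
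$$\mathcal S=\sum_{i=0}^nA_{c_i}(\gamma_i)+\sum_{i=1}^ng_i(x_i)$$
has a minimizer. Set $S_0=u_{c_0}^+(x_0^*)+u_{c_n}^-(x_{n+1}^*)$. For this minimizer,
$$S_0+\sum_{i=1}^n(B_i+g_i)(x_i)-(n+1)\zeta\leq\mathcal S\leq S_0+\sum_{i=1}^n(B_i+g_i)(x_i^*)+(n+1)\zeta .$$
Hence every $x_i$ is interior to $Q_i$. The same inequalities give
$$A_{c_i}(\gamma_i)\leq u_{c_i}^+(x_i)+u_{c_i}^-(x_{i+1})+2(n+1)\zeta,$$
so every $\gamma_i$ is cheap.

By the choice of the $g_i$, the functional $\mathcal S$ differs from $\int L\,dt+\sum_mW(\theta(m))$ by a locally constant quantity. The minimizer therefore solves the Euler--Lagrange equation of $L$ between integer times, and its momentum jumps by $\nabla W$ at integer times.

By item 3 of Lemma~\ref{lower}, each unit interval of $\gamma_i$ contains a time at which $|v-v_{c_i}|\leq C\e^{1/6}$. At this time, $|I-c_i|\leq C\e^{1/6}$. Since $|\dot I|\leq C|k|\e^{9/10}$, the same bound holds along all of $\gamma_i$.

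It remains to realize the kick by a smooth Hamiltonian. Let $\varphi^t$ be the flow of $H+V$ from time $0$ to time $t$, let $\pi(\theta,I)=\theta$, and let $\varrho\geq0$ be a smooth function of integral $1$ supported in $(0,1)$. We set
$$F=V-\varrho(t)\,W\circ\pi\circ(\varphi^t)^{-1},\qquad 0\leq t\leq1,$$
extended periodically. The flow of $H+F$ on $[0,1]$ is
$$(\theta,I)\longmapsto\varphi^t\Big(\theta,\ I+\Big(\int_0^t\varrho\Big)\nabla W(\theta)\Big).$$
So $H+F$ has a solution which coincides with our minimizer just before each integer time, and stays at distance $O(\|W\|_{C^1})$ from it in between. The function $F$ is arbitrarily small and does not depend on $T$. Theorem 1 is proved. \hfill$\square$

\section{Proof of Theorem 2}

\subsection{Charts and resonant amplitude}

We will take $\eta_0<1$, so that $\dd<1$ on $\mathcal U$. We may therefore suppose that $b\leq1/100$. For an integer $N\geq7$, we set
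$$r=40N,\qquad \lambda=\e^{-1/N},\qquad \Lambda=\lambda^{3/2},\qquad R(\e)=1+1/|\log\e| .$$
Finitely many losses of the form $\Lambda^{C}$ occur below, with exponents that depend only on $d$. We fix $N$ so large that all of them are at most $\e^{-b/2}$. Multiplicative constants may depend on $h$ and $N$. They are absorbed by taking $\e\leq\e_*(h,b)$.

In this subsection and the next two, $H$ is smooth and $\|H-h\|_{C^r}\leq1$.

\begin{definition}
An \emph{$\e$-chart} for $H$ is a pair $(\Phi,h')$, formed by a change of variables and a smooth function of $I$ with bounded derivatives of order at least two, such that
\begin{enumerate}
\item $\|\Phi-\id\|_{C^4}+\|h'-h\|_{C^5}\leq\delta_0-\e^{1/2}$,
\item $\|\Phi-\id\|_{C^m}\leq\lambda^m$ for $1\leq m\leq r$, and $\|h'-h\|_{C^m}\leq\lambda^m$ for $1\leq m\leq r+3$,
\item $f:=\Phi^*H-h'$ satisfies $|f|\leq\e$ on $\A_{R(\e)}$.
\end{enumerate}
\end{definition}

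If an $\e$-chart exists, then $\dd(H)\leq\e$. Fix such a chart. The chain rule gives $\|f\|_{C^r(\A_2)}\leq C\lambda^r$. The function $h'$ satisfies (\ref{conv}) with $2K$ in place of $K$. The frequency map $\omega=\nabla h'$ is thus a diffeomorphism of $\R^d$, and items 1 and 2 give
\begin{equation}\label{om}
\|D^m\omega\|+\|D^m\omega^{-1}\|\leq C\Lambda^{m-1},\qquad 1\leq m\leq r+2 .
\end{equation}

Let $R_1<R_2$ divide $[R(\e^{3/2}),R(\e)]$ into three equal parts. Choose a cutoff $0\leq\vartheta(I)\leq1$, equal to $1$ for $|I|\leq R_1$ and to $0$ for $|I|\geq R_2$, with derivatives of order $m$ bounded by $C_m|\log\e|^m$.

Let $S$ be the convolution at scale $1/\Lambda$ with a Schwartz kernel whose Fourier transform equals $1$ near $0$ and is supported in the unit ball. Then $g=S(\vartheta f)$ is a trigonometric polynomial of degree at most $\Lambda$ in $(\theta,t)$, and
\begin{equation}\label{sm}
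\|g\|_{C^m}\leq C_m\e\Lambda^m\quad(m\geq0),\qquad \|g-\vartheta f\|_{C^4}\leq C\Lambda^{4-r}\lambda^r\leq\e^{19}.
\end{equation}

We denote by $\bar g(I)$ the mean value of $g$ and by $\hat g_\nu(I)$ its Fourier coefficients. For a primitive $\nu=(k,l)$ with $k\neq0$, we set
$$g_\nu(\phi,I)=\sum_{m\neq0}\hat g_{m\nu}(I)e^{2\pi im\phi},\qquad \Pi_\nu=\{y\in\R^d\,;\ k\cdot y+l=0\}.$$
The same notation is used for other functions, and $\Pi_\nu$ is defined in the same way when $\nu$ is not primitive. The \emph{resonant amplitude} of the chart is
$$a=\max_{|\nu|\leq\Lambda}\ \sup\{|g_\nu(\phi,I)|\,;\ \phi\in\T,\ \omega(I)\in\Pi_\nu\}.$$

\subsection{Small amplitude: a better chart}

\begin{prop}\label{step}
If $a<\e^{8/5}$, then $H$ has an $\e^{3/2}$-chart.
\end{prop}

\begin{proof}
For an integer vector $\nu=(k,l)$ with $0<|\nu|\leq\Lambda$, set $F_\nu=\hat g_\nu\circ\omega^{-1}$. If $k=0$, let $\chi_\nu=\hat g_\nu/(2\pi il)$. Otherwise, let $\pi_\nu$ be the orthogonal projection on $\Pi_\nu$, and let
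$$\chi_\nu(I)=\frac{F_\nu(y)-F_\nu(\pi_\nu y)}{2\pi i\,(k\cdot y+l)}
=\frac1{2\pi i|k|^2}\int_0^1k\cdot\nabla F_\nu\big(\pi_\nu y+u(y-\pi_\nu y)\big)\,du,\qquad y=\omega(I).$$
The last expression shows that there is no small divisor. By (\ref{om}) and (\ref{sm}), the real function $\chi=\sum\chi_\nu e^{2\pi i(k\cdot\theta+lt)}$ satisfies
$$\|\chi\|_{C^m}\leq C\e\Lambda^{d+2+m},\qquad m\leq r+1 .$$
Since $|F_\nu|\leq a$ on $\Pi_\nu$, we have
$$\big|(\omega\cdot\partial_\theta+\partial_t)\chi-(g-\bar g)\big|\leq C\Lambda^{d+1}a .$$

Set $\Phi_+=\Phi\circ\Psi_\chi$ and $h_+=h'+\bar g$. The map $\Psi_\chi$ sends $\A_{R(\e^{3/2})}$ into $\A_{R_1}$, where $\vartheta=1$. On $\A_{R(\e^{3/2})}$, Taylor's formula gives
$$\Phi_+^*H=h'+g-(\omega\cdot\partial_\theta+\partial_t)\chi+O(\e^2\Lambda^C+\e^{19}).$$
Hence $|\Phi_+^*H-h_+|\leq\e^{3/2}$ on this set, which is item 3.

The left-hand side of item 1 increases by at most $\e\Lambda^C\leq\e^{1/2}-\e^{3/4}$. So item 1 holds for $\e^{3/2}$.

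Finally, $\|D^m(\Psi_\chi-\id)\|\leq\e^{1/2}\Lambda^{m-1}$ for $1\leq m\leq r$. The chain rule then gives $\|\Phi_+-\id\|_{C^m}\leq C\lambda\Lambda^{m-1}\leq\Lambda^m$. Also, $\|h_+-h\|_{C^m}\leq\lambda^m+C\e\Lambda^m\leq\Lambda^m$. Since $\Lambda=(\e^{3/2})^{-1/N}$, this is item 2.
\end{proof}

\subsection{Large amplitude: diffusion}

\begin{prop}\label{stop}
If $a\geq\e^{8/5}$, then $H$ is a $C^\infty$ limit of Hamiltonians which have a $(T,\e^{b/2})$-drift for every $T$.
\end{prop}

\begin{proof}
$\bullet$ We first find a wall which persists along a long piece of resonance. Let $\nu=(k,l)$ achieve the maximum in the definition of $a$. On the affine space $\R\times\Pi_\nu$, the function
$$q(\phi,y)=g_\nu(\phi,\omega^{-1}(y))$$
is bounded by $a$, and its derivatives of order $N$ are bounded by $C\e\Lambda^N$. The Landau--Kolmogorov inequality gives
$$\|Dq\|\leq Ca\,(\e/a)^{1/N}\Lambda\leq a\Lambda^2 .$$
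Since $q$ has zero mean in $\phi$, there are $y_*\in\Pi_\nu$ and $\phi_0,\phi_1$ such that $q(\phi_1,y_*)-q(\phi_0,y_*)\geq a/2$. Hence $q(\phi_1,y)-q(\phi,y)\geq a/4$ whenever $|\phi-\phi_0|\leq\Lambda^{-3}$, $y\in\Pi_\nu$ and $|y-y_*|\leq\Lambda^{-3}$.

For such $\phi$ and $y$, set $I=\omega^{-1}(y)$. By (\ref{sm}), the quantity $\vartheta(I)\big(f_\nu(\phi_1,I)-f_\nu(\phi,I)\big)$ is at least $a/5$. Therefore
\begin{equation}\label{wall}
|I|\leq R_2\qquad\text{and}\qquad f_\nu(\phi_1,I)-f_\nu(\phi,I)\geq a/5 .
\end{equation}

$\bullet$ We now avoid the double resonances. Let $\nu'=(k',l')$ be an integer vector with $|\nu'|\leq15\Lambda$, not parallel to $\nu$. On $\Pi_\nu$, the affine function $k'\cdot y+l'$ either has a gradient of norm $|k\wedge k'|/|k|\geq1/\Lambda$, or is a constant of modulus at least $1/\Lambda$.

Since $d\geq2$, the ball of center $y_*$ and radius $\Lambda^{-3}/2$ in $\Pi_\nu$ has positive dimension. The proportion of this ball on which $|k'\cdot y+l'|<\Lambda^{-d-6}$ is $O(\Lambda^{-d-2})$, and there are $O(\Lambda^{d+1})$ vectors $\nu'$. So the ball contains a point $y_0$ where all these functions have modulus at least $\Lambda^{-d-6}$. Set $I_0=\omega^{-1}(y_0)$ and $\rho=\Lambda^{-d-8}$. Then
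\begin{equation}\label{div}
|k'\cdot\omega(I)+l'|\geq\Lambda^{-d-6}/2\qquad\text{for }|I-I_0|\leq\rho .
\end{equation}

$\bullet$ We construct a normal form on this ball. Let $\vartheta'$ be a cutoff with the same bounds as $\vartheta$, supported in $|I|\leq R(\e)$ and equal to $1$ for $|I|\leq(R_2+R(\e))/2$. The function $g'=S(\vartheta'f)$ satisfies the analogue of (\ref{sm}). In particular, it is $\e^{19}$-close to $f$ in $C^4$ on the ball.

We look for $\chi=\chi_1+\dots+\chi_{15}$. Give $g'$ the weight $1$ and $\chi_j$ the weight $j$, and expand $(E+h'+g')\circ\Psi_\chi$ in a finite Lie series. The term of weight $j$ has the form
$$P_j-(\omega\cdot\partial_\theta+\partial_t)\chi_j,$$
where $P_1=g'$, and $P_j$ is a trigonometric polynomial of degree at most $j\Lambda$ built from $h'$, $g'$ and $\chi_1,\dots,\chi_{j-1}$. By (\ref{div}), we can choose $\chi_j$ so as to remove from $P_j$ all the harmonics which are not multiples of $\nu$. By induction, $P_j$ and $\chi_j$ are $O(\e^j\Lambda^C)$ in each of the finitely many $C^m$ norms that are needed. Here $C$ depends only on $d$, because the number of steps and of derivatives is fixed.

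We cut $\chi$ off between the radii $\rho/2$ and $\rho$, and we set $\Psi=\Phi\circ\Psi_\chi$. For $|I-I_0|\leq\rho/3$, we obtain
$$\Psi^*H=h'(I)+Z(k\cdot\theta+lt,I)+R,\qquad Z=\bar g'+g'_\nu+O(\e^2\Lambda^C),\qquad R=O(\e^{16}\Lambda^C),$$
with estimates in $C^3$.

$\bullet$ We apply Theorem 1. Let $\psi(I)$ be a cutoff around $I_0$ between the radii $\rho/4$ and $\rho/3$. Let $\Gamma$ be the preimage under $\omega$ of a segment of $\Pi_\nu$ with center $y_0$ and length $2\Lambda^{-d-9}$. It lies within distance $\rho/8$ of $I_0$.

The Hamiltonian $h'+\psi Z+\psi R$ satisfies (H1) and (H2), with $\phi=k\cdot\theta+lt-\phi_0$. It satisfies (H3) by (\ref{wall}), because $w\leq\Lambda^{-3}$ and
$$\e^{8/5}/5-\e^2\Lambda^C\geq\e^{5/3}.$$
Let $F$ be given by Theorem 1. Since $\e^{1/7}=o(\rho)$, the corresponding solutions stay in the region where $\psi=1$. Their images under $\Psi$ are therefore solutions of
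$$H'=H+(\psi F)\circ\Psi^{-1},$$
contained in the interior of $\A_3$.

Their mean velocities on the initial and final intervals are within $C\e^{1/7}+O(1/T)$ of the two ends of the segment. For large $T$, they differ by more than $\Lambda^{-d-9}\geq\e^{b/2}$. The map $\Psi$ is smooth and does not depend on $F$, so $H'$ is arbitrarily $C^\infty$-close to $H$.
\end{proof}

\subsection{End of the proof}

We set $\eta_0=\e_*$. The set $\mathcal O_T$ is open, because $\dd$ is continuous and the drift is defined by a strict inequality on a compact piece of orbit.

Let us check that $\{\dd>0\}$ is dense. If $\dd(H)=0$, Ascoli's theorem gives a $C^1$ symplectic embedding $\Phi$ and a strongly convex $C^{1,1}$ function $h'$ such that $\Phi^*H=h'$ on $\A_1$. There is $I$ with $|I|<1$ and $\nabla h'(I)$ rational. The image under $\Phi$ of the corresponding torus is filled with periodic orbits of $H$ of a common period. So the Hamiltonians of Proposition~C satisfy $\dd>0$.

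It is therefore enough to approximate a smooth $H\in\mathcal U$ with $\dd(H)>0$. The pair $(\id,h)$ is an $\e_*$-chart for $H$. We apply Proposition~\ref{step} as long as possible. Since every $\e$-chart satisfies $\e\geq\dd(H)$, the process stops at an $\e$-chart whose amplitude is at least $\e^{8/5}$.

Proposition~\ref{stop} then gives Hamiltonians $H'$, arbitrarily close to $H$, with a $(T,\e^{b/2})$-drift. By continuity, $0<\dd(H')\leq2\e$ when $H'$ is close enough to $H$. Since $(2\e)^b<\e^{b/2}$, we get $H'\in\mathcal O_T$. \hfill$\square$

\section{Applications}

\subsection{Robust stability forces integrability}

An integrable system has no drift: its mean velocities on long intervals are constant along each orbit. Theorem 2 gives a quantitative converse, with no assumption on the perturbation other than its size.

\begin{cor}
Let $p\geq1$, and let $\mathcal U$ be given by Theorem 2 for $b=1/p$ and $s=\infty$. Let $H\in\mathcal U$ and $T,\delta>0$. If no Hamiltonian in some $C^\infty$ neighborhood of $H$ has a $(T,\delta)$-drift, then
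$$\dd(H)\leq\delta^p .$$
\end{cor}

\begin{proof}
Every $H'\in\mathcal O_T$ in this neighborhood satisfies $\dd(H')^{1/p}<\delta$. Such Hamiltonians accumulate on $H$, and $\dd$ is continuous.
\end{proof}

\subsection{Particular cases: potentials and autonomous systems}

For a potential, the scheme stops at its first step, and the drift is bounded below in terms of the potential itself.

\begin{cor}
Let $h=|I|^2/2$ and $b>0$, and let $r,\eta_0$ be as in Theorem 2. Let $V(\theta)$ be any nonzero smooth function with zero mean and $\|V\|_{C^r}<\eta_0$. Then $h+V$ has arbitrarily $C^\infty$-small time-periodic perturbations with a $(T,\|V\|_{C^0}^b)$-drift for every $T$.
\end{cor}

\begin{proof}
Set $\e=\|V\|_{C^0}$, so that $(\id,h)$ is an $\e$-chart. By (\ref{sm}), the function $g-\bar g$ is $2\e^{19}$-close to $V$ at $I=0$. It is the sum of $O(\Lambda^d)$ functions $g_\nu$ with $\nu=(k,0)$, and all of these are resonant at $I=0$. Hence $a\geq c_*\e\Lambda^{-d}\geq\e^{8/5}$, and Proposition~\ref{stop} applies.
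\end{proof}

Finally, consider an autonomous integrable Hamiltonian $\mathcal H_0(I,E)$ with $d+1\geq3$ degrees of freedom. Suppose that it is strictly quasi-convex near a point of the level $\{\mathcal H_0=e\}$ where $\partial_E\mathcal H_0>0$. Near this point, the level $e$ of a nearby Hamiltonian $\mathcal H(\theta,t,I,E)$ is a graph $E=-H(\theta,t,I)$. On this level, the orbits parametrized by the angle $t$ are those of $H$, and mean velocities become ratios of frequencies. The reduced Hamiltonian $h$ of $\mathcal H_0$ is convex.

The map $\mathcal H\mapsto H$ is continuous. It is also open, since replacing $E$ with $E+H'-H$ in $\mathcal H$, near the level, replaces $H$ with $H'$. So the preimage of $\mathcal O_T$ is open and dense. Theorem 2 therefore holds in a full neighborhood of $\mathcal H_0$, on the prescribed energy level, with $\dd$ computed for the reduced Hamiltonian.

\begin{thebibliography}{MVV87}

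\bibitem[ABC05]{ABC} M.-C. Arnaud, C. Bonatti, S. Crovisier, \emph{Dynamiques symplectiques g\'en\'eriques}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[Arn64]{Arn64} V. I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Dokl. Akad. Nauk SSSR 156 (1964).

\bibitem[Arn94]{Arn94} V. I. Arnold, \emph{Mathematical problems in classical physics}, in Trends and Perspectives in Applied Mathematics, Springer, 1994.

\bibitem[Ber08]{Ber} P. Bernard, \emph{The dynamics of pseudographs in convex Hamiltonian systems}, J. Amer. Math. Soc. 21 (2008).

\bibitem[BKZ16]{BKZ} P. Bernard, V. Kaloshin, K. Zhang, \emph{Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math. 217 (2016).

\bibitem[Bes96]{Bes} U. Bessi, \emph{An approach to Arnold's diffusion through the calculus of variations}, Nonlinear Anal. 26 (1996).

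\bibitem[Che12]{Che} C.-Q. Cheng, \emph{Arnold diffusion in nearly integrable Hamiltonian systems}, arXiv:1207.4016.

\bibitem[CX23]{CX} C.-Q. Cheng, J. Xue, \emph{Arnold diffusion for nearly integrable Hamiltonian systems}, Sci. China Math. 66 (2023).

\bibitem[CY04]{CY} C.-Q. Cheng, J. Yan, \emph{Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004).

\bibitem[DK07]{DK} D. Dolgopyat, R. Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. 136 (2007).

\bibitem[Dou88]{Dou} R. Douady, \emph{Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem[Gul26]{Gul} A. Gulkanov, \emph{The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three or more degrees of freedom}, arXiv:2612.36634.

\bibitem[KZ20]{KZ} V. Kaloshin, K. Zhang, \emph{Arnold diffusion for smooth systems of two and a half degrees of freedom}, Ann. of Math. Studies 208, 2020.

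\bibitem[Ma\~n96]{Man} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).

\bibitem[Mar16]{Mar} J.-P. Marco, \emph{Arnold diffusion for cusp-generic nearly integrable convex systems on $\mathbb A^3$}, arXiv:1602.02403.

\bibitem[Mat91]{Mat91} J. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991).

\bibitem[Mat93]{Mat93} J. Mather, \emph{Variational construction of connecting orbits}, Ann. Inst. Fourier 43 (1993).

\bibitem[Mat04]{Mat04} J. Mather, \emph{Arnold diffusion I: announcement of results}, J. Math. Sci. 124 (2004).

\bibitem[Mos66]{Mos} J. Moser, \emph{A rapidly convergent iteration method and non-linear differential equations I, II}, Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem[MVV87]{MVV} K. Mulmuley, U. Vazirani, V. Vazirani, \emph{Matching is as easy as matrix inversion}, Combinatorica 7 (1987).

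\bibitem[Nek77]{Nek} N. N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977).

\bibitem[Rob70]{Rob} R. C. Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. 92 (1970).

\bibitem[Sab15]{Sab} L. Sabbagh, \emph{An inclination lemma for normally hyperbolic manifolds with an application to diffusion}, Ergodic Theory Dynam. Systems 35 (2015).

\end{thebibliography}

\end{document}
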